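\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathcal{F}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tor}{Tor}
\setlist[enumerate]{label=(\roman*)}

\title{On the topologisability of division rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ring topology, Zariski topology, non-topologisable ring,
  division ring, strong colouring}

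\begin{document}
\begin{abstract}
  In a Hausdorff ring topology, the non-solutions of any polynomial
  equation form an open set, so the algebraic structure of a ring
  bounds its topologies from below. For infinite rings which are
  countable or commutative, it has been known since 1970 that a
  non-discrete Hausdorff ring topology nevertheless exists. Whether
  this holds for all infinite associative rings is a question going
  back to Arnautov.

  We give a negative answer. We prove in ZFC that every countable
  division ring embeds into a division ring of cardinality $\aleph_1$
  whose only ring topologies are the discrete and the indiscrete one.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
A \emph{ring topology} is a topology on a ring which makes subtraction
and multiplication jointly continuous. A ring is
\emph{topologisable} if it has a non-discrete Hausdorff ring
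topology. The basic constraint on such topologies comes from
equations: the set on which two terms differ has to be open. For
equations in one variable, these sets generate the \emph{Zariski
  topology}. The same notions make sense for groups and semigroups,
where the constraint can be very strong. Pinsker and
Schindler~\cite{PS} showed for a large class of $\omega$-categorical
structures that it forces every Hausdorff semigroup topology on the
endomorphism monoid to contain the topology of pointwise convergence.
They also found a structure for which the Zariski topology is strictly
coarser than the latter; see~\cite{NGMP,MP} for subsequent work.

Can the algebraic structure of an infinite object force
\emph{discreteness}? For groups, this was asked by
Markov~\cite{Markov}. Shelah~\cite{Shelah} built a non-topologisable
group from the continuum hypothesis, Hesse~\cite{Hesse} gave an
example in ZFC, and Ol'shanskii~\cite{Olsh} found a countable one.
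More recently, Po\'or and Rinot~\cite{PR} obtained groups of Shelah's
type in ZFC by means of strong colourings.

For rings, the evidence has pointed the other way.
Kiltinen~\cite{Kiltinen} topologised all infinite fields.
Arnautov~\cite{ArnComm} and, for rings with identity, Hochster and
Kiltinen~\cite{HK} did the same for infinite commutative rings.
Arnautov also proved that every countably infinite ring is
topologisable~\cite{ArnCount}. He did construct an infinite
non-topologisable ring~\cite{ArnEx}, but its multiplication is not
associative. This left the following question, to which we know of no
earlier answer, even under additional set-theoretic axioms. We refer
to~\cite{AGM} for an account of the topologisation problem.

\begin{question}\label{q:main}
  Is every infinite associative ring topologisable? Is at least every
  infinite division ring topologisable?
\end{question}

\subsection{Our work}
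We answer both parts of Question~\ref{q:main} in the negative: every
countable division ring embeds into a non-topologisable division ring
of cardinality $\aleph_1$ (Corollary~\ref{cor:main}). In particular,
there are examples in every characteristic. The proof is carried out
in ZFC, and the cardinality is the least possible by~\cite{ArnCount}.

The topological part resembles the mechanism of~\cite[Section~3]{PS}.
There, one starts from a set of non-solutions, which is open for
algebraic reasons, and transports it by translations. A single value
is then isolated using two copies of a structure which meet in just
one point. For us, two translates meeting only in $0$ rule out
countable neighbourhoods of $0$, while the non-solutions of a single
equation $p=1$, together with translations, rule out uncountable ones.
Here $p$ is a polynomial in several variables; equations in one
variable could not achieve this (Remark~\ref{rem:zariski}).

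The distinction between countable and uncountable neighbourhoods is
Shelah's~\cite{Shelah}, and the idea of steering a transfinite
sequence of amalgamations by a strong colouring and a subadditive
function is that of Po\'or and Rinot~\cite{PR}. Both works impose
relations by small cancellation theory for groups. Our main task is to
find a substitute for division rings. In~\cite[Section~4]{PS}, a word
with constants is controlled by evaluating it along fresh points, so
that no unwanted coincidences occur. A similar role is played here by
\emph{expanding} tuples, whose entries send any independent vectors to
almost independent ones. Such tuples allow us to impose a relation,
and they remain expanding afterwards, so the process can be repeated.
The tools for this are Cohn's coproducts and derivations in the style
of Bergman and Dicks~\cite{BD} and Schofield~\cite{Schofield}.

Section~\ref{sec:prelim} collects the results we quote. In
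Section~\ref{sec:suff}, we reduce non-topologisability to an algebraic
condition, and in Section~\ref{sec:counter} we construct division
rings satisfying it.

\section{Preliminaries}\label{sec:prelim}

\subsection{Division rings, vector spaces, derivations}
From now on, rings are associative and unital. All division rings
occurring in one argument have the same prime field $k$. We write
$\gen{M,N}$ for the division subring generated by $M$ and $N$, and
$K(\bar u)$ for the one generated by $K$ and a tuple $\bar u$. Let
$K\subseteq L$ be division rings and let $Z$ be a finite subset of a
right $L$-vector space. Then $ZK$ denotes the $K$-linear span of $Z$
and $\rk_KZ$ its dimension over $K$. We use $\rk_KZ$ for left vector
spaces as well.

A \emph{derivation} from a ring $P$ to a $P$-bimodule $B$ is an
additive map $\delta$ with $\delta(ab)=\delta(a)b+a\delta(b)$. If $P$
is a division ring, then the preimage of any sub-bimodule of $B$ is a
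division subring of $P$. For a division subring $N$ of $P$, the map
\[
  \iota\colon P\to P\otimes_NP,\qquad \iota(a):=1\otimes a-a\otimes1,
\]
is a derivation. Its kernel is $N$, because $1$ and $a$ are
independent over $N$ if $a\notin N$. For an element $x$ of a right
$P$-space $X$, we put $x(a\otimes b):=xa\otimes b\in X\otimes_NP$.

\subsection{Coproducts and free tuples}
A \emph{fir} is a nonzero ring whose one-sided ideals are all free of
unique rank. An $n\times n$ matrix is \emph{full} if it is not a
product of an $n\times r$ and an $r\times n$ matrix with $r<n$. We
denote pushouts of rings by $L*_KK'$ and put
$K\langle\bar x\rangle:=K*_kk\langle\bar x\rangle$, where
$k\langle\bar x\rangle$ is the free algebra on a finite tuple $\bar x$.

\begin{theorem}[{Cohn, see \cite[Chapters~4 and~5]{CohnSF} and
    \cite[Chapters~2 and~7]{CohnFIR}}]\label{thm:cohn}
  \hspace{0mm}
  \begin{enumerate}
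  \item If $K$ is a common division subring of the division rings $L$
    and $K'$, then $L*_KK'$ and $K\langle\bar x\rangle$ are firs.
  \item Over a fir, submodules of free modules are free.
  \item Every fir $R$ embeds into a division ring $\UU(R)$, generated
    by $R$, over which all full matrices over $R$ are invertible.
    Every homomorphism from $R$ to a ring which makes all full
    matrices invertible extends uniquely to $\UU(R)$.
  \end{enumerate}
\end{theorem}

We write $L\circ_KK':=\UU(L*_KK')$. This division ring is generated by
$L$ and $K'$, so it is countable if they are. A tuple $\bar u$ in a
division ring $P\supseteq K$ is \emph{free over $K$} if the
homomorphism $K\langle\bar x\rangle\to P$ given by
$\bar x\mapsto\bar u$ makes all full matrices invertible. In this case
$K(\bar u)\cong\UU(K\langle\bar x\rangle)$. Hence any two free tuples
of the same length correspond under an isomorphism over $K$ of the
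division rings they generate.

\begin{lemma}\label{lem:der}
  \hspace{0mm}
  \begin{enumerate}
  \item Let $P=L\circ_KK'$ and let $N$ be a division ring with
    $K\subseteq N\subseteq L$. There is a derivation
    $\delta_N\colon P\to P\otimes_NP$ which agrees with $\iota$ on $L$
    and vanishes on $K'$.
  \item Let $\bar u$ be free over $K$ and put $F=K(\bar u)$. For each
    $i$, there is a derivation $\partial_i\colon F\to F\otimes_kF$
    which maps $u_i$ to $1\otimes1$ and vanishes on $K$ and on the
    other entries of $\bar u$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $R$ be the fir $L*_KK'$ or $K\langle\bar x\rangle$,
  respectively, and let $B$ be the target bimodule. Consider the ring
  $\UU(R)\oplus B$ in which $B$ is an ideal of square zero. By the
  universal property of $R$, the prescribed values determine a
  homomorphism $R\to\UU(R)\oplus B$ whose first component is the
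  inclusion. Full matrices become invertible modulo $B$, hence
  invertible. So the homomorphism extends to $\UU(R)$. The first
  component of the extension is the identity, and the second is the
  required derivation.
\end{proof}

Conversely, derivations detect freeness. The argument is of a known
homological type, compare~\cite{BD,Jaikin}.

\begin{lemma}\label{lem:jacobi}
  Let $K\subseteq P$ be division rings, let $w_1,\dots,w_q\in P$, and
  let $\delta\colon P\to B$ be a derivation vanishing on $K$. Suppose
  that the map $(P\otimes_kP)^q\to B$ which is given on the $j$-th
  summand by $a\otimes b\mapsto a\delta(w_j)b$ is injective. Then
  $\bar w$ is free over $K$.
\end{lemma}
\begin{proof}
  Put $R=K\langle x_1,\dots,x_q\rangle$ and view $P$ as an
  $R$-bimodule via $\bar x\mapsto\bar w$. As a tensor ring over $K$,
  the ring $R$ has the standard exact sequence of bimodules
  (see~\cite{BD})
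  \[
    0\to(R\otimes_kR)^q\to R\otimes_KR\to R\to0,
  \]
  in which the $j$-th generator is sent to $1\otimes x_j-x_j\otimes1$.
  It splits as a sequence of left modules, so applying $P\otimes_R-$
  gives a free resolution of the right $R$-module $P$. Therefore
  $\Tor_1^R(P,P)$ is the kernel of the map
  $(P\otimes_kP)^q\to P\otimes_KP$ given on the $j$-th summand by
  $a\otimes b\mapsto a\otimes w_jb-aw_j\otimes b$. Composing this map
  with $a\otimes b\mapsto a\delta(b)$ yields the map in the statement.
  Thus $\Tor_1^R(P,P)=0$.

  Let $A$ be an $n\times n$ matrix over $R$ which is not invertible
  over $P$, and take a nonzero row $v$ over $P$ with $vA=0$. Let $I$
  and $J$ be the image and the kernel of the map of right modules
  $R^n\to P$, $c\mapsto vc$. By Theorem~\ref{thm:cohn}(ii), the module
  $J$ is free and $\Tor^R_2$ vanishes. Hence $\Tor_1^R(I,P)$ embeds
  into $\Tor_1^R(P,P)=0$, and
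  \[
    0\to J\otimes_RP\to P^n\to I\otimes_RP\to0
  \]
  is exact. The last term maps onto $P$, so $J$ has a basis of fewer
  than $n$ elements. Since the columns of $A$ lie in $J$, the matrix
  $A$ is not full.
\end{proof}

\subsection{Colourings}
We need two theorems of ZFC, both due to Todorcevic.

\begin{theorem}[{\cite{TodActa} and \cite[Section~3.2]{TodWalks}}]
  \label{thm:tod}
  \hspace{0mm}
  \begin{enumerate}
  \item There is a map $\chi\colon[\omega_1]^2\to\omega_1$ which
    attains every value on $[I]^2$ for every uncountable
    $I\subseteq\omega_1$.
  \item There is a map $\varrho\colon[\omega_1]^2\to\omega$ such that
    for all $\gamma<\beta<\alpha<\omega_1$,
    \begin{align}
      \varrho(\gamma,\alpha)&\neq\varrho(\beta,\alpha),\label{r1}\\
      \varrho(\gamma,\alpha)&\leq
        \max\{\varrho(\gamma,\beta),\varrho(\beta,\alpha)\},\label{r2}\\
      \varrho(\gamma,\beta)&\leq
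        \max\{\varrho(\gamma,\alpha),\varrho(\beta,\alpha)\}.\label{r3}
    \end{align}
  \end{enumerate}
\end{theorem}
The second map is called $\bar\rho$ in~\cite{TodWalks}. Replacing it
by $2\varrho+2$, we assume that its values are even and positive. We
regard $\chi$ as a map to $\omega\times\omega\times\omega_1\times\omega$.

\begin{lemma}\label{lem:thin}
  For $m<\omega$, every uncountable $I\subseteq\omega_1$ has an
  uncountable subset on all of whose pairs $\varrho$ exceeds $m$.
\end{lemma}
\begin{proof}
  The sets $H_\alpha=\{\gamma<\alpha:\varrho(\gamma,\alpha)\leq m\}$
  are finite by~\eqref{r1}. If $\beta\in H_\alpha$, then
  $H_\beta\subsetneq H_\alpha$ by~\eqref{r2}. So any uncountable
  subset of $I$ on which $|H_\alpha|$ is constant will do.
\end{proof}

\section{A sufficient condition}\label{sec:suff}
In this section we introduce the polynomial $p$ and explain how it
restricts the topologies of a division ring.

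\begin{notation}
  A \emph{block} is a $12$-tuple $e=(a_1,\dots,a_6,b_1,\dots,b_6)$ of
  ring elements. We put
  \[
    e[y]:=\sum_{i=1}^6a_iyb_i.
  \]
  A sequence $\bar e=(e_1,\dots,e_q)$ of blocks is also regarded as a
  $12q$-tuple of elements, and $\bar e[y]$ denotes the $q$-tuple
  $(e_1[y],\dots,e_q[y])$. For a $156$-tuple $\bar u$, split into
  thirteen blocks $f_0,\dots,f_{12}$, we define
  \[
    p(\bar u,y,z):=(t_1,\dots,t_{12})[y]-t_0,
    \qquad\text{where }t_j:=f_j[z].
  \]
  Thus $p$ is a polynomial in $158$ non-commuting variables, with
  integer coefficients and without constant term. Products such as
  $s\bar us$ are formed entrywise.
\end{notation}

\begin{definition}
  An uncountable division ring $D$ is \emph{rich} over a countable
  division subring $D_0$ if for every uncountable $S\subseteq D$ there
  is a sequence $\bar e$ of $156$ blocks in $D_0$ with the following
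  property: for all $s\in D\setminus\{0\}$ and $c\in D$, there exist
  $y,z\in S$ such that
  \[
    p(s\,\bar e[y]\,s,\,y,\,z)=c.
  \]
\end{definition}

\begin{proposition}\label{prop:rich}
  If $D$ is rich over $D_0$, then every ring topology on $D$ is
  discrete or indiscrete.
\end{proposition}
\begin{proof}
  Suppose that some ring topology is neither. The closure of $\{0\}$
  is a proper ideal, hence zero, so the topology is Hausdorff.

  Every neighbourhood $U$ of $0$ is uncountable. Otherwise, there is
  $g\neq0$ which is not of the form $uv^{-1}$ with
  $u,v\in U\setminus\{0\}$. Since $x\mapsto gx$ is a homeomorphism,
  $U\cap gU=\{0\}$ would be a neighbourhood of $0$.

  The non-solutions of $p=1$ form an open subset of $D^{158}$
  containing the origin. Choose a neighbourhood $U$ of $0$ such that
  $p$ omits the value $1$ on $U^{158}$. Then choose a neighbourhood
  $V\subseteq U$ of $0$ such that any sum of six products of three
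  elements of $V$ lies in $U$. Let $\bar e$ be given by richness for
  $S=V$. As translations are continuous, the elements $s$ with
  $sa,as\in V$ for all entries $a$ of $\bar e$ form a neighbourhood of
  $0$. Fix such an $s\neq0$. For $y\in V$, each entry of
  $s\,\bar e[y]\,s$ has the form $\sum_{i=1}^6(sa_i)y(b_is)$ and thus
  lies in $U$. Hence $p(s\,\bar e[y]\,s,y,z)\neq1$ for all $y,z\in V$,
  contrary to the choice of $\bar e$.
\end{proof}

\begin{remark}\label{rem:zariski}
  The Zariski topology of an infinite ring is never discrete. Indeed,
  the coefficients of finitely many one-variable inequations satisfied
  by $0$ lie in a countably infinite subring. This subring is
  topologisable by~\cite{ArnCount}, so the inequations also have a
  nonzero common solution. On a rich division ring, the Zariski
  topology is therefore strictly coarser than the intersection of all
  Hausdorff ring topologies.
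\end{remark}

\section{Counterexample}\label{sec:counter}
We build a rich division ring as a union of $\aleph_1$ countable ones.
Each of these arises from its predecessors in $\omega$ amalgamation
steps, and each step imposes at most one relation $p(\bar u,y,z)=c$.

\subsection{Definitions, notation and preliminary properties}
Both of the following notions are left-right symmetric. Whenever we
verify one of them, we treat right vector spaces only; the other case
follows by passing to opposite rings.

\begin{definition}\label{def:exp}
  Let $K\subseteq L$ be division rings.
  \begin{enumerate}
  \item A tuple $(u_1,\dots,u_m)$ in $L$ is \emph{expanding over $K$}
    if for all $k$-independent vectors $x_1,\dots,x_r$ of a right
    $L$-space, the set $Z=\{x_lu_i:l\leq r,\ i\leq m\}$ satisfies
    \[
      \rk_KZ-2\rk_LZ\geq(m-2)r,
    \]
    and the same holds for the sets $\{u_ix_l\}$ in left $L$-spaces.
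  \item Let $L$ and $K'$ be division subrings of a division ring $L'$,
    both containing $K$. We call $(K,L)\to(K',L')$ \emph{tame} if
    every finite subset $Z$ of a left or right $L'$-space satisfies
    \[
      \rk_KZ-\rk_{K'}Z\leq2(\rk_LZ-\rk_{L'}Z).
    \]
  \end{enumerate}
\end{definition}

\begin{lemma}\label{lem:exp}
  Let $K\subseteq L$ be division rings and let $\bar u$ be a tuple in
  $L$.
  \begin{enumerate}
  \item Whether $\bar u$ is expanding over $K$ does not change if $L$
    is replaced by $K(\bar u)$.
  \item If $\bar u$ is expanding over $K$, then so is $s\bar us$ for
    every $s\in K\setminus\{0\}$.
  \item If $\bar u$ is expanding over $K$ and $(K,L)\to(K',L')$ is
    tame, then $\bar u$ is expanding over $K'$.
  \item If $\bar u$ is free over $K$, then it is expanding over $K$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Put $F=K(\bar u)$. For~(i), note that an $L$-space is an $F$-space
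  in which $\rk_L\leq\rk_F$, and that embedding an $F$-space $X$ into
  $X\otimes_FL$ turns $\rk_F$ into $\rk_L$ without changing $\rk_K$.
  For~(ii), apply the definition to the vectors $x_ls$. Item~(iii)
  holds since tameness says that
  $\rk_{K'}Z-2\rk_{L'}Z\geq\rk_KZ-2\rk_LZ$.

  For~(iv), let $x_1,\dots,x_r$ be $k$-independent in a right
  $F$-space $X$. Let $Z$ be as in Definition~\ref{def:exp}(i) and let
  $W$ be the $K$-span of $Z\cup\{x_1,\dots,x_r\}$. The multiplication
  map $W\otimes_KF\to X$ has image $ZF$, and its kernel contains the
  $mr$ elements $\theta_{li}=x_l\otimes u_i-x_lu_i\otimes1$. These are
  $F$-independent: the map $W\otimes_KF\to X\otimes_kF$,
  $x\otimes a\mapsto x\partial_j(a)$, sends
  $\sum_{l,i}\theta_{li}a_{li}$ to $\sum_lx_l\otimes a_{lj}$, which
  vanishes only if all $a_{lj}$ do. Hence $\dim_KW\geq mr+\rk_FZ$.
  Since $\rk_KZ\geq\dim_KW-r$ and $\rk_FZ\leq r$, we obtain
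  $\rk_KZ-2\rk_FZ\geq(m-2)r$.
\end{proof}

To compare ranks over different division rings, we use the following
spaces.

\begin{notation}\label{not:T}
  Let $P=L\circ_KK'$ and let $Z$ be a finite subset of a right
  $P$-space $X$. For a division ring $F$ with
  $K\subseteq F\subseteq P$, let $T_F\subseteq X\otimes_KP$ be the
  kernel of the natural map $ZK\otimes_KP\to X\otimes_FP$. The image of
  this map is $ZF\otimes_FP$, so $T_F$ is a right $P$-subspace of
  $T_P$ with
  \[
    \dim_PT_F=\rk_KZ-\rk_FZ.
  \]
  Since $\delta_K$ vanishes on $K'$, there is an additive map
  $\Delta\colon X\otimes_{K'}P\to X\otimes_KP$ with
  $\Delta(x\otimes a)=x\delta_K(a)$.
\end{notation}

\begin{lemma}\label{lem:coprod}
  In the situation of Notation~\ref{not:T}, the following hold.
  \begin{enumerate}
  \item If $\theta\in T_L$ has image $\theta'$ in $X\otimes_{K'}P$,
    then $\theta=\Delta(\theta')$.
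  \item We have $\rk_KZ-\rk_{K'}Z\leq\rk_LZ-\rk_PZ$. In particular,
    $(K,L)\to(K',P)$ is tame, and by symmetry so is $(K,K')\to(L,P)$.
  \item We have $\gen{N,K'}\cap L=N$ for every division ring $N$
    between $K$ and $L$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  \textbf{(i).} The derivation $\delta':=\iota-\delta_K$ vanishes on
  $L$, and in $X\otimes_KP$ we have
  \[
    x\otimes a=x\delta_K(a)+x\delta'(a)+xa\otimes1.
  \]
  The last two summands define maps which factor through
  $X\otimes_LP$, so they vanish on $T_L$.

  \textbf{(ii).} By~(i), we have $T_L\cap T_{K'}=0$. Hence $T_{K'}$
  embeds into $T_P/T_L$, which has dimension $\rk_LZ-\rk_PZ$.

  \textbf{(iii).} The kernel of $\delta_N$ contains $\gen{N,K'}$ and
  meets $L$ in $N$.
\end{proof}

Finally, we describe the data carried from one amalgamation step to
the next.

\begin{definition}
  A \emph{frame} is a finite chain $\FF$ of countable division rings.
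  Its least member $K$ is the \emph{bottom} and its greatest member
  $L$ is the \emph{top}.
  \begin{enumerate}
  \item A pair $(\bar u,y)\in L^{156}\times L$ is \emph{good} in $\FF$
    if $\bar u$ is expanding over $K$ and some member of $\FF$
    contains all entries of $\bar u$ but not $y$.
  \item A frame $\FF'$ with bottom $K'$ and top $L'\supseteq L$
    \emph{extends} $\FF$ if $K'\cap L=K$, if $(K,L)\to(K',L')$ is
    tame, and if every member of $\FF$ has the form $N'\cap L$ with
    $N'\in\FF'$.
  \end{enumerate}
\end{definition}
By Lemma~\ref{lem:exp}, a good pair $(\bar u,y)$ remains good in every
extension, and $(s\bar us,y)$ is good as well for each nonzero $s$ in
the bottom.

\subsection{Proof strategy}
Our construction yields the following.

\begin{theorem}\label{thm:main}
  For every countable division ring $E$, there are division rings
  $E\subseteq D_0\subseteq D$ such that $D_0$ is countable,
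  $|D|=\aleph_1$, and $D$ is rich over $D_0$.
\end{theorem}

Together with Proposition~\ref{prop:rich}, this settles
Question~\ref{q:main}.

\begin{corollary}\label{cor:main}
  Every countable division ring embeds into a division ring of
  cardinality $\aleph_1$ whose only Hausdorff ring topology is the
  discrete one.
\end{corollary}

There are three kinds of steps. The first merely enlarges the bottom
of a frame, the second creates a good pair, and the third uses a good
pair to impose a relation. In all three lemmas, $\FF$ is a frame with
bottom $K$ and top $L$, and $K'$ is a countable division ring
containing $K$.

\begin{lemma}\label{lem:idle}
  The frame $\FF$ has an extension with bottom $K'$ and top
  $L\circ_KK'$.
\end{lemma}

\begin{lemma}\label{lem:create}
  Let $y\in L\setminus K$, and let $\bar e$ be a sequence of $156$
  blocks in $K'$ which is expanding over $K$. Then $\FF$ has an
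  extension with bottom $K'$ and top $L\circ_KK'$ in which
  $(\bar e[y],y)$ is good.
\end{lemma}

\begin{lemma}\label{lem:relate}
  Let $(\bar u,y)$ be good in $\FF$, let $z\in K'\setminus K$ and let
  $c\in K$. Then $\FF$ has an extension with bottom $K'$ in whose top
  $p(\bar u,y,z)=c$ holds.
\end{lemma}

The proofs of these lemmas are postponed to
Subsection~\ref{sec:details}.

\begin{proof}[Proof (of Theorem~\ref{thm:main} given
  Lemmas~\ref{lem:idle}, \ref{lem:create} and~\ref{lem:relate})]
  Put $E_0=E$. For odd $n$, let $E_n=E_{n-1}(\bar e_n)$, where
  $\bar e_n$ is a sequence of $156$ blocks which is free over
  $E_{n-1}$. For even $n>0$, let $E_n=E_{n-1}$. Starting from
  $D_0=\bigcup_nE_n$, we construct a strictly increasing continuous
  chain $(D_\alpha)_{\alpha<\omega_1}$ of countable division rings,
  whose union will be $D$. The elements of
  $D_{\alpha+1}\setminus D_\alpha$ are said to have \emph{level}
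  $\alpha$. Whenever a countable division ring $F$ is constructed, we
  fix enumerations of $F$ and of $F^{157}$.

  At stage $\alpha$, we build frames $\FF^\alpha_n$ for $n<\omega$,
  each extending the previous one. Their bottoms $K^\alpha_n$ will
  have union $D_\alpha$, and we define $D_{\alpha+1}$ as the union of
  their tops $L^\alpha_n$. The definition of an extension then gives
  \begin{equation}\label{eq:strong}
    L^\alpha_n\cap D_\alpha=K^\alpha_n.
  \end{equation}

  \textbf{(1).} \emph{The bottoms.} Suppose that all stages below
  $\alpha$ are complete. By~\eqref{r1}, only finitely many
  $\beta<\alpha$ satisfy $\varrho(\beta,\alpha)\leq n$. If there are
  none, put $K^\alpha_n:=E_n$. Otherwise, put $K^\alpha_n:=L^\beta_n$
  for the largest such $\beta$. We claim the following for all
  $\gamma<\alpha$.
  \begin{enumerate}[label=(\alph*)]
  \item We have $E_n\subseteq K^\alpha_n$. If
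    $\varrho(\gamma,\alpha)\leq n$, then
    $L^\gamma_n\subseteq K^\alpha_n$.
  \item If $\varrho(\gamma,\alpha)>n$, then $K^\alpha_n$ has no
    element of level $\gamma$.
  \item If $n$ is odd, then $\bar e_n$ is expanding over
    $K^\alpha_{n-1}$.
  \end{enumerate}
  We argue by induction on $\alpha$. In the first case of the
  definition, (a) and~(b) are trivial and~(c) is
  Lemma~\ref{lem:exp}(iv). So let $K^\alpha_n=L^\beta_n$.

  For~(a), we have $E_n\subseteq K^\beta_n\subseteq L^\beta_n$. If
  $\varrho(\gamma,\alpha)\leq n$, then $\gamma\leq\beta$. In case
  $\gamma<\beta$, \eqref{r3} gives $\varrho(\gamma,\beta)\leq n$, so
  $L^\gamma_n\subseteq K^\beta_n\subseteq L^\beta_n$.

  In~(b), we have $\gamma\neq\beta$, and the case $\gamma>\beta$ is
  trivial. If $\gamma<\beta$, then $\varrho(\gamma,\beta)>n$
  by~\eqref{r2}. An element of level $\gamma$ in $L^\beta_n$ would lie
  in $K^\beta_n$ by~\eqref{eq:strong}, contradicting~(b) for $\beta$.

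  In~(c), we have $K^\alpha_{n-1}=L^\beta_{n-1}$ since $\varrho$ takes
  only even values. By the construction in~(2) below, $L^\beta_n$ is
  the coproduct $L^\beta_{n-1}\circ_{K^\beta_{n-1}}K^\beta_n$. Thus
  $(K^\beta_{n-1},K^\beta_n)\to(L^\beta_{n-1},L^\beta_n)$ is tame by
  Lemma~\ref{lem:coprod}(ii). Now apply Lemma~\ref{lem:exp}(iii)
  and~(c) for $\beta$.

  By~(a), the sequence $(K^\alpha_n)_n$ is increasing with union
  $D_\alpha$.

  \textbf{(2).} \emph{The frames.} Let $\FF^\alpha_0$ consist of
  $K^\alpha_0=E$ and any countable division ring properly containing
  it. For $n>0$, we extend $\FF^\alpha_{n-1}$ to a frame
  $\FF^\alpha_n$ with bottom $K^\alpha_n$ as follows. New elements are
  always named so as to lie outside $D_\alpha$.

  If $n$ is odd, we pick $y\in L^\alpha_{n-1}\setminus K^\alpha_{n-1}$
  and apply Lemma~\ref{lem:create} to $y$ and $\bar e_n$, as we may
  by~(a) and~(c). By dovetailing the enumerations of the countably
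  many tops, we arrange that every element of level $\alpha$ is picked
  at some odd step.

  If $n$ is even, there is at most one $\gamma<\alpha$ with
  $\varrho(\gamma,\alpha)=n$. Suppose that it exists and that
  $\chi(\gamma,\alpha)=(m,i,\xi,j)$ with $m<n$ and $\xi\leq\alpha$.
  Let $(\bar u,y)$ be the $i$-th element of $(L^\alpha_m)^{157}$, let
  $z$ be the last entry of the $i$-th element of $(L^\gamma_m)^{157}$,
  and let $c$ be the $j$-th element of $D_\xi$. If
  \begin{equation}\label{eq:legal}
    (\bar u,y)\text{ is good in }\FF^\alpha_{n-1},\qquad
    z\in K^\alpha_n\setminus K^\alpha_{n-1},\qquad c\in K^\alpha_{n-1},
  \end{equation}
  then we apply Lemma~\ref{lem:relate} to these data. In all other
  cases, we apply Lemma~\ref{lem:idle}.

  This completes the construction. Each level is nonempty and
  countable, so $|D|=\aleph_1$.

  \textbf{(3).} \emph{Richness.} Let $S\subseteq D$ be uncountable.
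  There are an uncountable $I\subseteq\omega_1$ and elements
  $y_\alpha\in S$ of level $\alpha$ for $\alpha\in I$. Shrinking $I$,
  we may assume that all $y_\alpha$ are picked at the same odd step
  $h$. We show that $\bar e:=\bar e_h$ is as required.

  Let $s\neq0$ and $c$ be elements of $D$. Choose $\xi$ with
  $s,c\in D_\xi$, say with $c$ being the $j$-th element of $D_\xi$,
  and remove all $\alpha<\xi$ from $I$. For each $\alpha\in I$, there
  is $m\geq h$ with $s,c\in K^\alpha_m$. The pair
  $(s\,\bar e[y_\alpha]\,s,y_\alpha)$ is then good in $\FF^\alpha_n$
  for all $n\geq m$, and it is the $i$-th element of
  $(L^\alpha_m)^{157}$ for some $i$. Passing to an uncountable subset
  of $I$, we may assume that $m$ and $i$ do not depend on $\alpha$
  and, by Lemma~\ref{lem:thin}, that $\varrho>m$ on $[I]^2$.

  By Theorem~\ref{thm:tod}(i), there are $\gamma<\alpha$ in $I$ with
  $\chi(\gamma,\alpha)=(m,i,\xi,j)$. Consider step
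  $n=\varrho(\gamma,\alpha)>m$ of stage $\alpha$. The data at this
  step are $(s\,\bar e[y_\alpha]\,s,y_\alpha)$, $z=y_\gamma$ and $c$.
  We have $y_\gamma\in L^\gamma_m\subseteq K^\alpha_n$ by~(a), and
  $y_\gamma\notin K^\alpha_{n-1}$ by~(b). Thus~\eqref{eq:legal} holds,
  and the construction ensures
  $p(s\,\bar e[y_\alpha]\,s,y_\alpha,y_\gamma)=c$.
\end{proof}

\begin{remark}
  Taking $s=1$ in the definition of richness shows that every proper
  subring of $D$ containing $D_0$ is countable.
\end{remark}

Our method needs the constants from $D_0$ to create good pairs, so it
does not decide the following question on J\'onsson rings
(compare~\cite{Coleman}).

\begin{question}
  Is there an uncountable division ring all of whose proper subrings
  are countable?
\end{question}

\subsection{Proof details}\label{sec:details}
All the estimates we need come from the next two lemmas. The first is
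a form of Sylvester's rank inequality.

\begin{lemma}\label{lem:sylv}
  Let $L$ be a division ring, $B$ an $L$-bimodule and
  $0\neq\eta\in B$. Let $x_1,\dots,x_n$ belong to a right $L$-space
  $X$ and $v_1,\dots,v_n$ to a left $L$-space $Y$. If
  $\sum_lx_l\otimes\eta\otimes v_l=0$ in $X\otimes_LB\otimes_LY$, then
  \[
    \rk_L\{x_1,\dots,x_n\}+\rk_L\{v_1,\dots,v_n\}\leq n.
  \]
\end{lemma}
\begin{proof}
  Choose bases $(x_i)_{i\in I}$ and $(v_j)_{j\in J}$ of the two spans
  among the given vectors. Write $x_l=\sum_ix_ia_{il}$ and
  $v_l=\sum_jb_{lj}v_j$. The hypothesis says that
  $\sum_la_{il}\eta b_{lj}=0$ for all $i\in I$ and $j\in J$. So the
  left linear map
  \[
    L^n\to B^J,\qquad
    (c_l)_l\mapsto\Big(\sum_lc_l\eta b_{lj}\Big)_{j\in J},
  \]
  vanishes on the $|I|$ independent rows $(a_{il})_l$. On vectors
  supported in $J$, it is given by $(c_j)_j\mapsto(c_j\eta)_j$ and is
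  therefore injective. Hence $|I|+|J|\leq n$.
\end{proof}

The \emph{rank} of a tensor over $k$ is the least number of elementary
tensors of which it is the sum. For a tuple $\nu$ of such tensors,
$\|\nu\|$ denotes the sum of the ranks of its entries.

\begin{lemma}\label{lem:key}
  Let $L\subseteq P$ be division rings, and let $\bar e$ be a sequence
  of blocks $e_j=(a_{j1},\dots,a_{j6},b_{j1},\dots,b_{j6})$,
  $1\leq j\leq q$, in $P$ which is expanding over $L$. Let $B$ be an
  $L$-bimodule, $0\neq\eta\in B$, and let $X$ be a right and $Y$ a left
  $P$-space. Define $\Phi\colon(X\otimes_kY)^q\to X\otimes_LB\otimes_LY$
  on the $j$-th summand by
  \[
    x\otimes v\mapsto\sum_{i=1}^6xa_{ji}\otimes\eta\otimes b_{ji}v.
  \]
  If $Z\subseteq X$ is finite and
  $\Phi(\nu)\in ZL\otimes_LB\otimes_LY$, then
  $\|\nu\|\leq\rk_LZ-\rk_PZ$.
\end{lemma}
\begin{proof}
  Write $\nu_j=\sum_{l=1}^{r_j}x_{jl}\otimes v_{jl}$ with $r_j$
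  minimal, and put $r=\|\nu\|=\sum_jr_j$. For each $j$, both families
  $(x_{jl})_l$ and $(v_{jl})_l$ are $k$-independent. Let $A$ be the
  $k$-span of all $x_{jl}$, so $\dim_kA\leq r$.

  Consider the $L$-linear map $(A\otimes_kL)^{12q}\to X$ which is
  $x\otimes\ell\mapsto xa\ell$ on the summand belonging to the entry
  $a$ of $\bar e$. As $\bar e$ is expanding, its kernel has dimension
  at most $2\dim_kA\leq2r$. The $6r$ vectors $x_{jl}a_{ji}$ are images
  of $L$-independent vectors, so their $L$-span $X_1$ has dimension at
  least $4r$. In the same way, the vectors $b_{ji}v_{jl}$ span a left
  $L$-space of dimension at least $4r$.

  Since $\Phi(\nu)$ vanishes in $(X/ZL)\otimes_LB\otimes_LY$,
  Lemma~\ref{lem:sylv} shows that the image of $X_1$ in $X/ZL$ has
  dimension at most $6r-4r=2r$. Thus $X_2:=X_1\cap ZL$ has dimension
  at least $2r$ over $L$. On the other hand, $X_2$ lies in the
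  $P$-span of $A$, whose dimension over $P$ is at most $r$. Therefore
  \[
    \rk_PZ\leq r+\dim_L(ZL/X_2)\leq\rk_LZ-r.\qedhere
  \]
\end{proof}

The following proposition takes the place of small cancellation
theory. It says that the elements $\bar e[y]$ are free, and that they
can be adjoined to $K'$ without capturing any further element of $L$.

\begin{proposition}\label{prop:sc}
  Let $P=L\circ_KK'$ and $y\in L\setminus K$, and let $\bar e$ be a
  sequence of $q$ blocks in $K'$ which is expanding over $K$. Put
  $\bar w=\bar e[y]$ and $K^+=K'(\bar w)$.
  \begin{enumerate}
  \item The tuple $\bar w$ is free over $K'$.
  \item We have $\gen{N,K^+}\cap L=N$ for every division ring $N$
    between $K$ and $L$.
  \item $(K,L)\to(K^+,P)$ is tame.
  \end{enumerate}
\end{proposition}
\begin{proof}
  By Lemmas~\ref{lem:coprod}(ii) and~\ref{lem:exp}(iii), the tuple
  $\bar e$ is expanding over $L$. Given a division ring $N$ between
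  $K$ and $L$ with $y\notin N$, we can thus apply Lemma~\ref{lem:key}
  to $B=L\otimes_NL$ and $\eta=1\otimes y-y\otimes1\neq0$. For $Y=P$,
  we identify $X\otimes_LB\otimes_LP$ with $X\otimes_NP$. Since
  $\delta_N(w_j)=\sum_ia_{ji}\eta b_{ji}$, the map $\Phi$ is then
  given on the $j$-th summand by
  \begin{equation}\label{eq:Phi}
    x\otimes v\mapsto x\,\delta_N(w_j)\,v.
  \end{equation}

  \textbf{(i).} Take $N=K$, $X=Y=P$ and $Z=\emptyset$.
  Lemma~\ref{lem:key} says that $\Phi$ is injective. As $\delta_K$
  vanishes on $K'$, Lemma~\ref{lem:jacobi} applies.

  \textbf{(ii).} If $y\in N$, then $\gen{N,K^+}=\gen{N,K'}$ and we use
  Lemma~\ref{lem:coprod}(iii). Let $y\notin N$ and take $X=Y=P$.
  By~\eqref{eq:Phi}, the image of $\Phi$ is the sub-bimodule generated
  by the elements $\delta_N(w_j)$. Its preimage under $\delta_N$ is a
  division ring containing $N$, $K'$ and $\bar w$. So for
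  $\ell\in\gen{N,K^+}\cap L$, there is $\nu$ with
  $\Phi(\nu)=\delta_N(\ell)=\iota(\ell)$. This element lies in
  $L\otimes_LB\otimes_LP$, and Lemma~\ref{lem:key} with $Z=\{1\}$
  gives $\nu=0$. Hence $\iota(\ell)=0$, that is, $\ell\in N$.

  \textbf{(iii).} Let $Z$ be a finite subset of a right $P$-space $X$
  and put $d=\rk_LZ-\rk_PZ$. In terms of Notation~\ref{not:T}, we have
  to show $\dim_PT_{K^+}\leq2d$. The quotient of $T_{K^+}$ by
  $T:=T_{K^+}\cap T_L$ embeds into $T_P/T_L$, which has dimension $d$.
  It therefore suffices to prove $\dim_PT\leq d$. We take $N=K$.

  Let $H$ be the additive subgroup of $X\otimes_{K'}P$ generated by
  all elements $x\otimes w_jv-xw_j\otimes v$. The elements $a\in P$
  such that $x\otimes av-xa\otimes v\in H$ for all $x\in X$ and
  $v\in P$ form a division ring, which contains $K'$ and $\bar w$.
  Consequently, $H$ is the kernel of
  $X\otimes_{K'}P\to X\otimes_{K^+}P$. By Lemma~\ref{lem:coprod}(i),
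  we get $T\subseteq\Delta(H)$. Moreover,
  \[
    \Delta(x\otimes w_jv-xw_j\otimes v)=x\,\delta_K(w_j)\,v,
  \]
  so $T$ is contained in the image of the map $\Phi$ for $Y=P$.

  Let $\theta_1,\dots,\theta_h$ be a basis of $T$, and choose
  $\nu^1,\dots,\nu^h\in(X\otimes_kP)^q$ with $\Phi(\nu^g)=\theta_g$.
  These are $P$-independent because $\Phi$ is right $P$-linear.
  Together they form one element $\nu$ of $(X\otimes_kY)^q$, where now
  $Y=P^h$. For each $j$, there is a $k$-subspace $A_j\subseteq X$ with
  $\nu_j\in A_j\otimes_kY$ whose dimension is the rank of $\nu_j$. All
  $\nu^g$ lie in $\bigoplus_j(A_j\otimes_kP)$, whence $h\leq\|\nu\|$.
  Finally, $\Phi(\nu)=(\theta_1,\dots,\theta_h)$ belongs to
  $ZL\otimes_LB\otimes_LY$, since each $\theta_g$ lies in
  $ZK\otimes_KP$. Lemma~\ref{lem:key} yields $h\leq\|\nu\|\leq d$.
\end{proof}

It remains to deduce the three lemmas on frames.

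\begin{proof}[Proof (of Lemma~\ref{lem:idle})]
  By Lemma~\ref{lem:coprod}, the division subrings $\gen{N,K'}$ of
  $L\circ_KK'$, for $N\in\FF$, form such an extension.
\end{proof}

\begin{proof}[Proof (of Lemma~\ref{lem:create})]
  Start with the extension from the previous proof. Let $N$ be the
  largest member of $\FF$ not containing $y$, and let $N_1$ be the
  next member. Put $\bar w=\bar e[y]$ and $M=\gen{N,K'(\bar w)}$. Then
  $\gen{N,K'}\subseteq M\subseteq\gen{N_1,K'}$, so after adding $M$ we
  still have a frame extending $\FF$. By Proposition~\ref{prop:sc}, we
  have $y\notin M$, and $\bar w$ is free, hence expanding, over $K'$.
  Thus $(\bar w,y)$ is good.
\end{proof}

\begin{proof}[Proof (of Lemma~\ref{lem:relate})]
  Let $M\in\FF$ contain the entries of $\bar u$ but not $y$. We
  produce one free extension of $M$ from $z$ and another from $y$, and
  then identify the two.

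  \textbf{(1).} \emph{The amalgam.} Put $M'=K'\circ_KM$. We apply
  Proposition~\ref{prop:sc}(i) with $K'$, $M$, $z$, $\bar u$ in the
  roles of $L$, $K'$, $y$, $\bar e$. It shows that
  $(t_0,\dots,t_{12}):=\bar u[z]$ is free over $M$.
  Lemma~\ref{lem:jacobi}, applied to the derivations
  $(\partial_1,\dots,\partial_{12})$ and $\partial_0$ of $M(\bar t)$,
  now shows that $(t_1,\dots,t_{12})$ is free over $M$ and that
  $t_0+c$ is free over $M(t_1,\dots,t_{12})$.

  Next, let $e$ be a block which is free over $M$, and put
  \[
    L^+=L\circ_MM(e),\qquad w=e[y],\qquad M^+=M(e,w).
  \]
  By Lemma~\ref{lem:exp}(iv) and Proposition~\ref{prop:sc}(i), the
  element $w$ is free over $M(e)$. So there is an isomorphism
  $M^+\to M(\bar t)\subseteq M'$ over $M$ with
  $e\mapsto(t_1,\dots,t_{12})$ and $w\mapsto t_0+c$. We identify these
  two division rings and put $L'=L^+\circ_{M^+}M'$. In $L'$, we have
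  \[
    p(\bar u,y,z)=e[y]-t_0=c.
  \]
  The division rings $\gen{N,K'}$, for $N\in\FF$, form a frame with
  bottom $K'$ and top $L'$. We check that it extends $\FF$.

  \textbf{(2).} \emph{Intersections.} Let $N\in\FF$. Suppose first
  that $M\subseteq N$, so that $\gen{N,K'}=\gen{N,M'}$.
  Lemma~\ref{lem:coprod}(iii), applied to $L'$ and $\gen{N,M^+}$,
  gives $\gen{N,M'}\cap L^+=\gen{N,M^+}$. By
  Proposition~\ref{prop:sc}(ii), the latter meets $L$ in $N$. Hence
  $\gen{N,K'}\cap L=N$, and in particular $M'\cap L=M$.

  Otherwise $N\subseteq M$, because $\FF$ is a chain. Then
  $\gen{N,K'}\subseteq M'$, so
  $\gen{N,K'}\cap L=\gen{N,K'}\cap M=N$ by Lemma~\ref{lem:coprod}(iii)
  applied to $M'$. The case $N=K$ gives $K'\cap L=K$.

  \textbf{(3).} \emph{Tameness.} Let $Z$ be a finite subset of an
  $L'$-space. Using Lemma~\ref{lem:coprod}(ii) for $M'$ and for $L'$,
  and Proposition~\ref{prop:sc}(iii) for $L^+$, we obtain
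  \begin{align*}
    \rk_KZ-\rk_{K'}Z&\leq\rk_MZ-\rk_{M'}Z\\
    &=(\rk_MZ-\rk_{M^+}Z)+(\rk_{M^+}Z-\rk_{M'}Z)\\
    &\leq2(\rk_LZ-\rk_{L^+}Z)+(\rk_{L^+}Z-\rk_{L'}Z)\\
    &\leq2(\rk_LZ-\rk_{L'}Z).
  \end{align*}
  Thus $(K,L)\to(K',L')$ is tame.
\end{proof}

\begin{thebibliography}{NGMP26}

\bibitem[Arn70a]{ArnCount} V.~I. Arnautov, \emph{Nondiscrete
  topologizability of countable rings}, Dokl. Akad. Nauk SSSR
  \textbf{191} (1970).

\bibitem[Arn70b]{ArnComm} V.~I. Arnautov, \emph{Nondiscrete
  topologizability of infinite commutative rings}, Dokl. Akad. Nauk
  SSSR \textbf{194} (1970).

\bibitem[Arn70c]{ArnEx} V.~I. Arnautov, \emph{An example of an
  infinite ring admitting only the discrete topology}, Mat. Issled.
  \textbf{5} (1970).

\bibitem[AGM96]{AGM} V.~I. Arnautov, S.~T. Glavatsky and
  A.~V. Mikhalev, \emph{Introduction to the theory of topological
  rings and modules}, Marcel Dekker, 1996.

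\bibitem[BD78]{BD} G.~M. Bergman and W.~Dicks, \emph{Universal
  derivations and universal ring constructions}, Pacific J. Math.
  \textbf{79} (1978).

\bibitem[Coh95]{CohnSF} P.~M. Cohn, \emph{Skew fields: theory of
  general division rings}, Cambridge University Press, 1995.

\bibitem[Coh06]{CohnFIR} P.~M. Cohn, \emph{Free ideal rings and
  localization in general rings}, Cambridge University Press, 2006.

\bibitem[Col96]{Coleman} E.~Coleman, \emph{Jonsson groups, rings and
  algebras}, Irish Math. Soc. Bull. \textbf{36} (1996).

\bibitem[Hes79]{Hesse} G.~Hesse, \emph{Zur Topologisierbarkeit von
  Gruppen}, Dissertation, Universit\"at Hannover, 1979.

\bibitem[HK70]{HK} M.~Hochster and J.~O. Kiltinen, \emph{Commutative
  rings with identity have ring topologies}, Bull. Amer. Math. Soc.
  \textbf{76} (1970).

\bibitem[JZ21]{Jaikin} A.~Jaikin-Zapirain, \emph{The universality of
  Hughes-free division rings}, Selecta Math. \textbf{27} (2021).

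\bibitem[Kil68]{Kiltinen} J.~O. Kiltinen, \emph{Inductive ring
  topologies}, Trans. Amer. Math. Soc. \textbf{134} (1968).

\bibitem[MP25]{MP} P.~Marimon and M.~Pinsker, \emph{A guide to
  topological reconstruction on endomorphism monoids and polymorphism
  clones}, arXiv:2512.01086.

\bibitem[Mar46]{Markov} A.~A. Markov, \emph{On unconditionally closed
  sets}, Mat. Sbornik \textbf{18} (1946).

\bibitem[NGMP26]{NGMP} J.~de la Nuez Gonz\'alez, Z.~Ghadernezhad,
  P.~Marimon and M.~Pinsker, \emph{Minimal and intrinsic topologies on
  monoids of elementary embeddings}, arXiv:2603.28419.

\bibitem[Ols80]{Olsh} A.~Yu. Ol'shanskii, \emph{A remark on a
  countable non-topologizable group}, Vestnik Moskov. Univ. Ser. I
  Mat. Mekh. (1980), no.~3.

\bibitem[PS23]{PS} M.~Pinsker and C.~Schindler, \emph{On the Zariski
  topology on endomorphism monoids of omega-categorical structures},
  arXiv preprint, August 2023.

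\bibitem[PR23]{PR} M.~Po\'or and A.~Rinot, \emph{A Shelah group in
  ZFC}, arXiv preprint, 2023.

\bibitem[Sch85]{Schofield} A.~H. Schofield, \emph{Representations of
  rings over skew fields}, Cambridge University Press, 1985.

\bibitem[She80]{Shelah} S.~Shelah, \emph{On a problem of Kurosh,
  J\'onsson groups, and applications}, in: Word Problems II,
  North-Holland, 1980.

\bibitem[Tod87]{TodActa} S.~Todorcevic, \emph{Partitioning pairs of
  countable ordinals}, Acta Math. \textbf{159} (1987).

\bibitem[Tod07]{TodWalks} S.~Todorcevic, \emph{Walks on ordinals and
  their characteristics}, Progress in Mathematics 263, Birkh\"auser,
  2007.

\end{thebibliography}
\end{document}
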